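\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exm}[thm]{Example}
\newtheorem{question}[thm]{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\cG}{\mathcal G}
\newcommand{\tcG}{\widetilde{\mathcal G}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fs}{\mathfrak s}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\scl}{scl}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Ham}{Ham}

\begin{document}

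\title{On Givental-type quasi-morphisms for contactomorphism groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a monotone homogeneous quasi-morphism on the universal cover of the contactomorphism group of every prequantization space with divisible Euler class over a closed semipositive symplectic manifold whose quantum cohomology has a field summand. We do the same for certain prequantizations of surfaces of genus at least two, and deduce that the Hamiltonian diffeomorphism groups of these surfaces carry non-zero Hofer-Lipschitz quasi-morphisms. The quasi-morphisms are obtained by duality from a Milnor--Wood inequality. The inequality comes from a fixed point formula on moduli spaces of closed holomorphic curves.
\end{abstract}

\section{Introduction}\label{sec:intro}

A \emph{homogeneous quasi-morphism} on a group is a real-valued function $q$ with the following properties:
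\begin{enumerate}
\item $q(f^n)=nq(f)$ for every element $f$ and every $n\in\Z$.
\item The \emph{defect} $D(q)=\sup_{f,g}|q(fg)-q(f)-q(g)|$ is finite.
\end{enumerate}
Such a function is constant on conjugacy classes and additive on commuting elements. If $q\neq 0$, then $|q|+D(q)+1$, redefined to be zero at the identity, is a stably unbounded conjugation-invariant norm.

The group studied here is the universal cover $\tcG$ of the identity component of the contactomorphism group of a closed contact manifold. It carries the relation $\succeq$ of Eliashberg and Polterovich \cite{EP}, and $q$ is called \emph{monotone} if $f\succeq g$ implies $q(f)\geq q(g)$. Fraser, Polterovich and Rosen \cite{FPR}, following Sandon \cite{Sandon}, showed that if $\succeq$ is a partial order and some Reeb flow is $1$-periodic, then $\tcG$ has a stably unbounded conjugation-invariant norm $\nu$. A non-zero monotone quasi-morphism is a stronger structure. It implies that $\succeq$ is a partial order, it bounds $\nu$ from below, and it shows that the commutator length is stably unbounded as well. Such quasi-morphisms have been constructed for:
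\begin{itemize}
\item the projective spaces $\R P^{2n+1}$, by Givental \cite{Givental};
\item certain prequantizations of even monotone toric manifolds, by Borman and Zapolsky \cite{BZ}, and of Grassmannians of $2$-planes, by Zapolsky \cite{Zap};
\item lens spaces, by Granja, Karshon, Pabiniak and Sandon \cite{GKPS}.
\end{itemize}
All of these rest on Givental's non-linear Maslov index, which is defined through generating functions. On the spheres $S^{2n+1}$, $n\geq1$, no such quasi-morphism exists \cite{EKP,FPR}. Floer theory proves orderability for further prequantization spaces \cite{AK,BKK}, and a Floer-theoretic approach to them has also been announced by Albers, Shelukhin and Zapolsky. Cant, Kilgore and Zhang \cite{CKZ} recently built a monotone Maslov-type index for certain quotients of contact manifolds with aspherical fillings.

The symplectic picture is much more complete. By work of Entov and Polterovich \cite{EP03,EP08}, the universal cover of $\Ham(M,\omega)$ has a Hofer-Lipschitz quasi-morphism as soon as the quantum cohomology of $M$ has a field summand. A monotone quasi-morphism for a prequantization of $M$ restricts to a quasi-morphism of this kind \cite{BenSimon,BZ}. It is therefore natural to ask whether the same algebraic condition suffices in the contact case.

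\medskip

We prove that it does, provided that $M$ is semipositive and the Euler class of the prequantization is divisible by an integer $k\geq 2$ (Theorem~\ref{thm-field}). The sphere shows that divisibility cannot simply be dropped. We also obtain monotone quasi-morphisms for prequantizations of surfaces of genus at least two, whose quantum cohomology has no field summand (Theorem~\ref{thm-surface}). It follows that the Hamiltonian diffeomorphism group of such a surface has a Hofer-Lipschitz quasi-morphism which restricts to the Calabi invariant on small discs (Corollary~\ref{cor-ham}). Calabi quasi-morphisms on these surfaces are due to Py \cite{Py}, but we do not know of an earlier one which is continuous in Hofer's metric; compare \cite{Kh}.

The quasi-morphisms are not given by a formula. In Section~\ref{sec:constr} we show that one exists if and only if the $n$-th power of the Reeb loop cannot be dominated by a product of $o(n)$ commutators. Section~\ref{sec:obstr} obstructs such a domination. It would produce a pseudoconvex disc bundle over $M\times\Sigma$, with $\Sigma$ a surface, on which $\Z_p$ acts and whose zero section contains curves with very positive normal bundle. These curves would be the only fixed points of $\Z_p$ on a compact moduli space of large dimension, and this violates the integrality of an equivariant index.

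Several ingredients have precedents. Entov \cite{Entov} bounded the commutator length in Hamiltonian groups by means of fibrations over surfaces and the quantum Euler class. The Milnor--Wood inequality for contact structures on circle bundles is due to Giroux \cite{Giroux}, and contact connections are studied in \cite{Lerman}. Holomorphic sections over the sphere are applied to positive loops in \cite{AFM}, and non-free $\Z_p$-actions on fillings are applied to orderability in \cite{CKZ}. The integrality argument is that of Atiyah and Bott \cite{AB}. Our one foundational input is the existence of global Kuranishi charts \cite{AMS,HS}, in a form equivariant under a finite group. It is stated as Theorem~\ref{thm-chart}.

\section{Constructions}\label{sec:constr}

\subsection{Preliminaries}

Let $(V,\xi)$ be a closed connected co-oriented contact manifold. Fix a contact form $\lambda$, and assume that its Reeb flow $e_t$ is $1$-periodic. The \emph{Hamiltonian} of a contact isotopy $f_t$ is the function $\lambda(\dot f_t)\circ f_t^{-1}$ on $V$. We write $X_F$ for the contact vector field with Hamiltonian $F$.

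Let $\tcG=\tcG(V)$ be the universal cover of the identity component of the contactomorphism group. It is a perfect group \cite{Ryb}. For $c\in\R$ denote by $e^c\in\tcG$ the class of the path $\{e_{ct}\}_{t\in[0,1]}$. The element $e=e^1$ is central.

We write $f\succeq g$ if $fg^{-1}$ is represented by an isotopy with non-negative Hamiltonian. This relation is reflexive, transitive and bi-invariant. It holds whenever $f$ and $g$ are generated by Hamiltonians $F\geq G$; see \cite{EP,FPR}. We do not assume that it is anti-symmetric. When it is, $V$ is called \emph{orderable}, and the norm of \cite{FPR} is
\[
\nu(f)=\min\{k\in\Z_{\geq0}\;:\;e^{-k}\preceq f\preceq e^k\}.
\]

\begin{defin}
A \emph{Maslov quasi-morphism} for $V$ is a monotone homogeneous quasi-morphism $q\colon\tcG\to\R$ with $q(e)=1$.
\end{defin}

Homogeneity and monotonicity give $q(e^c)=c$ for all real $c$. Hence
\begin{equation}\label{eq-lip}
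|q(f)|\leq \max |F|\qquad\text{if $f$ is generated by $F$.}
\end{equation}

\subsection{The quasi-morphism $q$}

\begin{defin}
We say that $V$ satisfies the \emph{Milnor--Wood inequality} with constant $C>0$ if for all integers $n,g\geq1$ and all $a_i,b_i\in\tcG$,
\[
e^n\preceq[a_1,b_1]\cdots[a_g,b_g]\quad\Longrightarrow\quad n\leq Cg .
\]
\end{defin}

The following statement is an ordered version of Bavard duality.

\begin{thm}\label{thm-dual}
$V$ has a Maslov quasi-morphism if and only if it satisfies the Milnor--Wood inequality. If the inequality holds with constant $C$, then there is a Maslov quasi-morphism of defect at most $C/2$.
\end{thm}

We use the stable commutator length of chains, for which we refer to \cite[Section 2.6]{Cal}. For $f_1,\dots,f_l\in\tcG$ let $\cl(f_1+\dots+f_l)$ be the least commutator length of a product $f_1'\cdots f_l'$, where $f_i'$ is conjugate to $f_i$. Put
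\[
\scl(f_1+\dots+f_l)=\lim_{m\to\infty}\frac1m\cl(f_1^m+\dots+f_l^m).
\]
As $\tcG$ is perfect, $\scl$ extends to a seminorm on the real vector space $\R[\tcG]$ with basis $\tcG$. This seminorm satisfies
\begin{equation}\label{eq-scl}
\scl(f^m-mf)=0,\qquad \scl(f+g-fg)\leq\tfrac12 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm-dual}]
A homogeneous quasi-morphism $q$ is at most $(2g-1)D(q)$ on a product of $g$ commutators. This proves the ``only if'' part.

Assume the inequality with constant $C$. Let $P\subset\R[\tcG]$ be the convex cone spanned by the elements $f\succeq\id$. We claim that
\begin{equation}\label{eq-dist}
\scl(e+y)\geq 1/C\qquad\text{for all }y\in P.
\end{equation}
By continuity we may assume that $y=\frac1n\sum n_if_i$, where $n$ and the $n_i$ are positive integers and $f_i\succeq\id$. Any product of $e^{nm}$ with conjugates of the elements $f_i^{n_im}$ is $\succeq e^{nm}$. For large $m$ its commutator length is therefore at least $nm/C$. Thus $\scl(e^n+\sum f_i^{n_i})\geq n/C$, and \eqref{eq-dist} follows from \eqref{eq-scl}.

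The function $\psi(x)=\inf_{y\in P}\scl(x+y)$ is sublinear. It satisfies $0\leq\psi\leq\scl$, it vanishes on $-P$, and $\psi(e)\geq1/C$. The Hahn--Banach theorem gives a linear functional $\ell\leq\psi$ with $\ell(e)=\psi(e)$. Then $|\ell|\leq\scl$, and $\ell\geq0$ on $P$. Set $q(f)=\ell(f)/\psi(e)$. By \eqref{eq-scl}, $q$ is a homogeneous quasi-morphism of defect at most $C/2$, and $q(e)=1$.

Finally, let $f\succeq g$. Then $f^mg^{-m}\succeq\id$ for all $m\geq1$, so
\[
mq(f)-mq(g)\geq q(f^mg^{-m})-D(q)\geq-D(q).
\]
Dividing by $m$ and letting $m\to\infty$ gives $q(f)\geq q(g)$.
\end{proof}

From now on $V$ is a \emph{prequantization} of a closed connected symplectic manifold $(M^{2n},\omega)$. That is, $V\to M$ is a principal $\R/\Z$-bundle, and $\lambda$ is a connection form with curvature $\omega$. The Euler class of $V$ is an integral lift of $-[\omega]$.

Recall that $M$ is \emph{semipositive} if there is no spherical class $A$ with $\omega(A)>0$ and $3-n\leq c_1(A)<0$. This holds if $M$ is monotone or if $\dim M\leq6$. Let $\K$ be an algebraic closure of $\Q((T))$. Let $QH(M)=H^*(M;\K)$ be the small quantum cohomology ring, in which a curve of class $A$ has weight $T^{\omega(A)}$. We say that $QH(M)$ \emph{has a field summand} if its even part splits as an algebra in the form $\K\oplus Q'$. This is the case, for instance, if the even part is semisimple.

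\begin{thm}\label{thm-field}
Suppose that $M$ is semipositive and that $QH(M)$ has a field summand. If the Euler class of $V$ is divisible in $H^2(M;\Z)$ by some integer $k\geq2$, then $V$ has a Maslov quasi-morphism.
\end{thm}

\begin{thm}\label{thm-surface}
Suppose that $M$ is a surface of genus $h\geq2$, and that the Euler number of $V$ has a prime factor greater than $2h-2$. Then $V$ has a Maslov quasi-morphism.
\end{thm}

Both theorems are proved in Section~\ref{sec:obstr}.

\begin{cor}
In the situation of either theorem, $V$ is orderable and $\nu\geq|q|$. Both $\nu$ and the commutator length are stably unbounded on $\tcG$. In particular, $\tcG$ is not uniformly perfect.
\end{cor}

\begin{proof}
If $V$ is not orderable, there is a contractible loop with positive Hamiltonian \cite{EP}. A high iterate of this loop shows that $\id\succeq e$, which contradicts $q(e)=1$. The inequality $\nu\geq|q|$ follows from monotonicity. The remaining claims follow from $q(e^m)=m$.
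\end{proof}

\subsection{Examples}

\begin{exm}
The quantum cohomology of a complex Grassmannian is semisimple \cite{Abrams}. So Theorem~\ref{thm-field} applies to all prequantizations of Grassmannians except the simply connected ones. For $M=\C P^n$ these are the lens spaces $S^{2n+1}/\Z_k$, $k\geq2$.
\end{exm}

\begin{exm}
The one-point blow-up of a closed non-uniruled symplectic manifold has a field summand in its quantum cohomology, by an observation of McDuff; see \cite{EP08}. Let $(M,\omega)$ be such a blow-up, of dimension $4$ or $6$, with $[\omega]$ integral. Theorem~\ref{thm-field} gives a prequantization of $(M,k\omega)$ with a Maslov quasi-morphism for every $k\geq2$. These bases are in general neither toric nor monotone.
\end{exm}

Our last example concerns area-preserving maps. A Hamiltonian on $M$ is \emph{normalized} if it has zero mean at each time.

\begin{cor}\label{cor-ham}
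Let $(M,\omega)$ be a closed surface of genus at least two. There are a homogeneous quasi-morphism $\mu$ on $\Ham(M,\omega)$ and a number $a>0$ with the following properties.
\begin{enumerate}
\item If $f$ and $g$ are generated by normalized Hamiltonians $F$ and $G$, then
\[
\int_0^1\min_M(F_t-G_t)\,dt\leq\mu(f)-\mu(g)\leq\int_0^1\max_M(F_t-G_t)\,dt .
\]
In particular, $\mu$ is Lipschitz in Hofer's metric.
\item If $f$ is generated by a Hamiltonian $F$ supported in a disc of area less than $a$, then
\[
\mu(f)=-\frac{1}{\int_M\omega}\int_0^1\!\!\int_MF_t\,\omega\,dt .
\]
\end{enumerate}
\end{cor}

\begin{proof}
Rescale $\omega$ so that the total area is a prime greater than $2h-2$, where $h$ is the genus. Let $V$ be the prequantization, and let $q$ be given by Theorem~\ref{thm-surface}. Pulling back normalized Hamiltonians to $V$ defines a homomorphism $f\mapsto\hat f$ from the universal cover of $\Ham(M,\omega)$ to $\tcG$. The group $\Ham(M,\omega)$ is simply connected \cite[Section 7.2]{Pbook}, so we may put $\mu(f)=q(\hat f)$.

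Let $c=\int\max(F_t-G_t)\,dt$. Then $\hat f\preceq\hat g\,e^{c}$, and $e^c$ commutes with $\hat g$. This gives the upper bound in (1), and the lower bound follows by symmetry.

A fibre of $V$ is a transverse knot. It is therefore a transverse push-off of a Legendrian knot \cite{EH}, and lies in a standard neighbourhood
\[
\{y^2+z^2<\varepsilon^2\}\subset\big(S^1\times\R^2,\ \ker(dz-y\,dx)\big)
\]
of that knot. A slightly smaller tube of the same form contains the preimage of some disc $U\subset M$. The flow $(x,y,z)\mapsto(x,\exp(-\tau)y,\exp(-\tau)z)$ multiplies $dz-y\,dx$ by $\exp(-\tau)$. Cut off its Hamiltonian outside the smaller tube. Conjugation by the resulting flow makes the Hamiltonian of any isotopy supported over $U$ arbitrarily small. By \eqref{eq-lip}, $q$ vanishes on such isotopies.

If $F$ is supported in $U$, then $\hat f$ is the product of such an isotopy with the commuting element $e^{-c}$, where $c$ is the mean of $F$ over $M\times[0,1]$. This proves (2) for $U$. Any closed disc of smaller area can be moved into $U$ by a Hamiltonian diffeomorphism, and $\mu$ is conjugation-invariant.
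\end{proof}

\section{Obstructions}\label{sec:obstr}

\subsection{Overview}

Fix a prime $p$ which divides the Euler class of $V$. Write $v_p$ for the $p$-adic valuation. Let $(\Sigma,j)$ be a closed Riemann surface of genus $g\geq2$, and put $B=M\times\Sigma$. An almost complex structure on $B$ is \emph{fibred} if the projection to $\Sigma$ is holomorphic and the restriction to each $M\times\{z\}$ is tamed by $\omega$.

\begin{defin}\label{def-count}
A \emph{rigid count} on $B$ is a triple $(\sigma,\gamma,\Phi)$, where $\sigma\in H_2(B;\Z)$ and $\gamma\geq1$ and $\Phi\neq0$ are integers, with the following property. There is a sequence of almost complex structures $J_B^i$, converging in $C^\infty$ to a fibred structure $J_B$, such that for each $i$:
\begin{itemize}
\item every $J_B^i$-holomorphic stable map of genus $\gamma$ in the class $\sigma$ is an embedding of a smooth curve, and is regular of index zero;
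\item the sum of the signs of these curves is $\Phi$.
\end{itemize}
The \emph{degree} $d$ of the count is the degree of $\sigma$ over $\Sigma$.
\end{defin}

\begin{thm}\label{thm-degree}
Let $(\sigma,\gamma,\Phi)$ be a rigid count on $B$ of degree $d$, where $1\leq d<p$. Let $N\geq 0$ be an integer, and suppose that $e^{pN+1}\preceq c$ for a product $c$ of $g$ commutators in $\tcG$. Then
\[
Nd\leq\frac{\omega(\sigma)}{p}+2\gamma-2+(p-1)\,v_p(\Phi).
\]
\end{thm}

The next two propositions supply the counts.

\begin{prop}\label{prop-field}
Suppose that $M$ is semipositive and $QH(M)$ has a field summand. There is a constant $C_1$ such that, for infinitely many $g$, the manifold $B$ has a rigid count of degree $1$ with $\gamma=g$ and $\omega(\sigma)+v_p(\Phi)\leq C_1g$.
\end{prop}

\begin{prop}\label{prop-surface}
Suppose that $M$ is a surface of genus $h\geq2$. For every $g\geq2$, the manifold $B$ has a rigid count with
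\[
\sigma=(2g-2)[M]+(2h-2)[\Sigma],\qquad \gamma=8(g-1)(h-1)+1,\qquad\Phi=\pm1.
\]
Its degree is $2h-2$.
\end{prop}

\begin{proof}[Proof of Theorems \ref{thm-field} and \ref{thm-surface}]
In the first case take any prime factor $p$ of $k$. In the second take a prime factor $p>2h-2$ of the Euler number. The three statements above give a constant $C_0$ and an infinite set $S$ of genera with the following property: if $g'\in S$ and $e^{pN+1}$ is dominated by a product of $g'$ commutators, then $N\leq C_0g'$.

Now let $e^n\preceq c$, where $c$ is a product of $g$ commutators and $n,g\geq1$. For $g'\in S$ with $g'\geq g$ put $m=\lfloor g'/g\rfloor$. Then $e^{mn}\preceq c^m$, and $c^m$ is a product of $g'$ commutators, some of which may be trivial. Hence
\[
\lfloor(mn-1)/p\rfloor\leq C_0g'.
\]
Divide by $m$ and let $g'\to\infty$. We get $n\leq pC_0g$, and Theorem~\ref{thm-dual} applies.
\end{proof}

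Sections~\ref{sub-conn} and \ref{sub-fix} prepare the proof of Theorem~\ref{thm-degree}, which is given in Section~\ref{sub-degree}. The two propositions are proved in Section~\ref{sub-count}.

\subsection{Contact connections}\label{sub-conn}

Let $S$ be an oriented surface. A \emph{connection} on $S\times V$ is a $1$-form $\theta$ which restricts to $\lambda$ on every fibre $\{z\}\times V$. A smooth family of elements of $\cG$, the identity component of the contactomorphism group, parametrized by $S$ acts on connections: pull back and then rescale. We call this a gauge transformation.

Let $H$ be the $d\theta$-orthogonal complement of $\xi$ in $\ker\theta$. It projects isomorphically to $TS$. The connection is \emph{positive} if $d\theta$ is positive on $H$, or equivalently if $\theta\wedge(d\theta)^{n+1}>0$. It is \emph{flat} if this form vanishes. Both conditions are gauge invariant.

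Suppose that $\theta=\lambda+F\,dt$ in positively oriented local coordinates $(\rho,t)$ on $S$. Then $H$ is spanned by $\partial_\rho$ and $\partial_t-X_F$, and
\[
d\theta(\partial_\rho,\partial_t-X_F)=\partial_\rho F.
\]
So parallel transport in the $t$-direction is generated by $-F$, and positivity means that $\partial_\rho F>0$.

Write $\Sigma=D\cup\Sigma'$, where $D$ is a disc with polar coordinates $(\rho,t)$, $\rho\leq 1$, $t\in\R/\Z$, and these coordinates extend to a collar in $\Sigma'$. For $m\in\Z$ let $\cV_m\to\Sigma$ be the bundle obtained by gluing $D\times V$ to $\Sigma'\times V$ through
\[
(\rho,t,x)\mapsto(\rho,t,e_{-mt}x).
\]
The gluing preserves $\lambda$ on the fibres, so connections on $\cV_m$ make sense. It pulls $\lambda+F\,dt$ back to
\begin{equation}\label{eq-glue}
\lambda+(F\circ e_{-mt}-m)\,dt .
\end{equation}
The space $\cV_m$ is also a principal circle bundle over $B$. It has a principal connection equal to $\lambda$ over $\Sigma'$ and to $\lambda-m\chi(\rho)\,dt$ over $D$, where $\chi$ increases from $0$ to $1$. The real Euler class is minus the class of the curvature. Its value on $\sigma\in H_2(B;\Z)$ is therefore $md-\omega(\sigma)$, where $d$ is the degree of $\sigma$ over $\Sigma$.

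\begin{lemma}\label{lem-conn}
If $e^{m+1}\preceq c$ for a product $c$ of $g$ commutators, then $\cV_m$ has a positive connection.
\end{lemma}

\begin{proof}
\noindent{\sc Step 1.} We have $c^{-1}=e^{-(m+1)}b$, where $b$ is represented by a non-positive isotopy. Reparametrize that isotopy to be constant near its ends. We see that $c^{-1}$ is generated by a Hamiltonian $-F_t$ which is $1$-periodic in $t$ and satisfies $F_t\geq m+1$.

\medskip\noindent{\sc Step 2.} The element $c^{-1}$ is also a product of $g$ commutators. Present $\Sigma'$ as a disc with $2g$ bands. Take the connection $\lambda$ over the disc. Over each band take a connection $\lambda+K_\tau\,d\tau$, where $\tau$ is the coordinate along the band and $K_\tau=0$ near its ends. The result is flat. We may choose the functions $K_\tau$ so that the transports along the bands represent any given $2g$ elements of $\tcG$. Thus we can arrange that transport around $\partial\Sigma'$, in the direction of increasing $t$, represents $c^{-1}$.

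This path differs from the flow of $-F_t$ by a contractible loop. A contraction of the loop defines a gauge transformation supported in the collar. After applying it we have a flat connection $\theta'$ over $\Sigma'$ which equals $\lambda+F_t\,dt$ near the boundary.

\medskip\noindent{\sc Step 3.} For a $1$-form $\beta$ on $\Sigma'$ put $\theta=\theta'+\varepsilon\beta$. Then
\[
\theta\wedge(d\theta)^{n+1}=\varepsilon\Big((n+1)\,\lambda\wedge(d\lambda)^n\wedge d\beta+\beta\wedge(d\theta')^{n+1}\Big)+O(\varepsilon^2).
\]
So there is a constant $C'$ such that $\theta$ is positive for small $\varepsilon>0$ whenever $d\beta>C'|\beta|$ pointwise, with respect to a fixed metric.

To find such a form, choose a Liouville form $\beta_0$ on $\Sigma'$, with Liouville field $Z$, and a function $\varphi$ with $d\varphi(Z)>0$ wherever $\beta_0\neq0$. Choose them so that near the boundary $\varphi$ depends only on $\rho$, and $\beta_0$ is $dt$ times a function of $\rho$. For $\beta=\exp(A\varphi)\beta_0$ we have
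\[
d\beta=\exp(A\varphi)\big(1+A\,d\varphi(Z)\big)\,d\beta_0 .
\]
The required inequality holds near the zeros of $\beta_0$ for all $A\geq0$, and it holds elsewhere for large $A$.

\medskip\noindent{\sc Step 4.} Near $\partial D$, in the trivialization over $D$, the connection $\theta$ has the form $\lambda+F'dt$ with $\partial_\rho F'>0$. By \eqref{eq-glue} and Step 1, $F'>0$ there if $\varepsilon$ is small. Hence $F'$ extends over $D$ so that $\partial_\rho F'>0$ for $\rho>0$ and $F'$ is a small positive multiple of $\rho^2$ near the centre. This extends $\theta$ to a positive connection on $\cV_m$.
\end{proof}

\subsection{A fixed point formula}\label{sub-fix}

Let $(X,\Omega)$ be a closed symplectic manifold and $J$ an almost complex structure tamed by $\Omega$. Let $G$ be a finite group acting on $X$ and preserving both. Let $\cM$ be a $G$-invariant subset, both open and closed, of the compact space of $J$-holomorphic stable maps of genus $\gamma$ in a given homology class.

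\begin{thm}[Global Kuranishi charts]\label{thm-chart}
There exist a compact Lie group $\Gamma$, a smooth $\Gamma\times G$-manifold $\cT$ on which $\Gamma$ acts with finite stabilizers, a $\Gamma\times G$-vector bundle $E\to\cT$ and a continuous equivariant section $\fs$ of $E$, with the following properties.
\begin{enumerate}
\item There is a $G$-equivariant homeomorphism $\fs^{-1}(0)/\Gamma\cong\cM$. The stabilizers in $\Gamma$ are the automorphism groups of the stable maps.
\item The bundles $E$ and $\cN=T\cT/\mathrm{Lie}(\Gamma)$ carry invariant complex structures.
\item Let $u\in\cM$ be a smooth embedded curve lying in the fixed set $X^G$. Then the virtual complex $G$-module $\cN_u-E_u$ is the index of the complex-linear part of the linearized Cauchy--Riemann problem at $u$. If $u$ is regular of index zero as a curve in $X^G$, then it is an isolated zero of the restriction of $\fs$ to $(\cT/\Gamma)^G$. The local degree of this restriction, as a section of $E^G$, is the sign of $u$.
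\end{enumerate}
\end{thm}

For trivial $G$ this is the construction of Abouzaid, McLean and Smith \cite[Section 4]{AMS} and of Hirschi and Swaminathan \cite{HS}. It gives a stable complex structure on $\cN-E$, and a stabilization of the chart makes both bundles complex.

The construction depends on auxiliary data on $X$: a complex-linear connection on $TX$, a Hermitian line bundle whose curvature tames $J$, and a rule which selects the unitary frames in a space of sections over each curve. It is natural under diffeomorphisms preserving $J$ and these data. For finite $G$ the data can be made invariant. One averages the connection, tensors together the translates of the line bundle, and averages the rule by taking centres of mass in the symmetric space of Hermitian forms. Then $G$ acts on the chart and commutes with $\Gamma$, and the equivariant smoothing theorem used in \cite{AMS} is applied to the compact group $\Gamma\times G$. Equivariant charts are worked out in this way for Hamiltonian actions of compact groups in \cite{Hirschi}; see also \cite[Section 6]{Yan}.

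Property (3) expresses how the complex structure is defined. The linearized operator is deformed to its complex-linear part, and this deformation respects the decomposition into $G$-isotypic summands.

\medskip

Now let $G=\Z_p$ and $\zeta=\exp(2\pi i/p)$. Let $W$ be the one-dimensional complex $G$-module on which a fixed generator acts by $\zeta$.

\begin{prop}\label{prop-fix}
Suppose that the fixed points of $G$ in $\cM$ are finitely many smooth embedded curves $u_1,\dots,u_l$ lying in $X^G$. Suppose that each $u_i$ is regular of index zero in $X^G$, with sign $\epsilon_i$. Suppose that the part of its linearized operator normal to $X^G$ is complex linear and surjective, with kernel $W^r$, where $r$ does not depend on $i$. If $\Phi=\sum\epsilon_i\neq0$, then
\[
r\leq(p-1)\,v_p(\Phi).
\]
\end{prop}

\begin{proof}
Take a chart as in Theorem~\ref{thm-chart}. The covectors on $\cT$ which annihilate the $\Gamma$-orbits form a bundle $T^*_\Gamma\cT$, which we identify with $\cN$. Pull back the $K$-theoretic Thom class of $\cN\oplus E$ under the map $(x,v)\mapsto(v,\fs(x))$. Since $\fs^{-1}(0)$ is compact, we get a compactly supported class in $K_{\Gamma\times G}(T^*_\Gamma\cT)$. It has an index in the sense of Atiyah \cite{Atiyah}; see also \cite[Section 2.3]{AMS}. The $\Gamma$-invariant part of the index is a finite-dimensional virtual $G$-module. Let
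\[
\chi(E,\fs)\in\Z[\zeta]
\]
be the trace of the generator on it.

The same definition applies to any complex equivariant bundle with an equivariant section whose zero set is compact. We use the following standard properties \cite{Atiyah}.
\begin{itemize}
\item The number $\chi$ is unchanged by homotopies of the section with compact total zero set.
\item It depends only on a neighbourhood of the zero set, and is additive over disjoint neighbourhoods.
\item It satisfies $\chi(E\oplus W,(\fs,0))=(1-\zeta^{-1})\chi(E,\fs)$.
\item Where $\Gamma$ acts freely, it is given by the usual $G$-index on the manifold $\cT/\Gamma$.
\end{itemize}

Each $u_i$ is regular in $X$, so it has a neighbourhood in $\cM$ equivariantly homeomorphic to a ball in $W^r$. Away from these points $G$ acts freely on $\cM$. Using cut-off coordinates near the $u_i$ and finitely many equivariant bump functions elsewhere, we find a continuous equivariant map $f\colon\cM\to W^m$, for some $m$, whose zeros are exactly the $u_i$. Extend $f$ equivariantly to $\cT/\Gamma$. The homotopy $(\fs,\tau f)$, $\tau\in[0,1]$, shows that
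\[
(1-\zeta^{-1})^m\chi(E,\fs)=\chi\big(E\oplus W^m,(\fs,f)\big).
\]
The right-hand side is a sum of local terms, one for each $u_i$.

Near $u_i$ the group $\Gamma$ acts freely, so the fixed point formula of Atiyah and Segal \cite{AS} applies. For a complex $G$-module $U$, let $\Delta(U)$ be the product of $1-\eta^{-1}$ over the eigenvalues $\eta\neq1$ of the generator. The local term at $u_i$ is the local degree of the section on the fixed locus, multiplied by $\Delta(E_{u_i}\oplus W^m)/\Delta(\cN_{u_i})$. By Theorem~\ref{thm-chart}(3), the degree is $\epsilon_i$ and $\cN_{u_i}-E_{u_i}=W^r$. So the local term is $\epsilon_i(1-\zeta^{-1})^{m-r}$, and summing gives
\[
\Phi=(1-\zeta^{-1})^{r}\,\chi(E,\fs).
\]
In $\Z[\zeta]$ the element $1-\zeta^{-1}$ generates a prime ideal whose $(p-1)$-st power is $(p)$. The inequality follows.
\end{proof}

\subsection{Bounding the degree}\label{sub-degree}

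We use one classical fact. Let $s$ be a function without critical points on an almost complex manifold, and put $\theta=-ds\circ J$. A level set of $s$ is \emph{strictly pseudoconvex} if $d\theta(v,Jv)>0$ for all non-zero $v\in\ker ds\cap\ker\theta$ along it. In that case the restriction of $s$ to a non-constant holomorphic curve cannot have a local maximum on this level.

\begin{proof}[Proof of Theorem \ref{thm-degree}]
Put $\delta=Nd-\omega(\sigma)/p$. If $\delta\leq2\gamma-2$ there is nothing to prove, so assume that $\delta>2\gamma-2$.

\medskip\noindent{\sc Step 1: the manifold $X$.} Since $p$ divides the Euler class, $V=Y/G$ for a principal circle bundle $Y\to M$, where $G=\Z_p$ is a subgroup of the circle. The form $\lambda_Y$, defined as $1/p$ times the pull-back of $\lambda$, is a connection form on $Y$ with curvature $\omega/p$. Let $\cY$ be the bundle built from $Y$ in the same way as $\cV_N$ is built from $V$. Then $\cY/G=\cV_{pN}$. By Lemma~\ref{lem-conn}, $\cV_{pN}$ has a positive connection. Its pull-back, divided by $p$, is a $G$-invariant positive connection $\theta$ on $\cY$.

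The space $\cY$ is the unit circle bundle of a Hermitian line bundle $\cL\to B$, and $c_1(\cL)(\sigma)=\delta$. Let $\theta_0$ be a principal connection on $\cY\to B$ which restricts to $\lambda_Y$ on each fibre of $\cY\to\Sigma$. Let $R$ generate the circle action.

Let $X=\mathbb P(\cL\oplus\C)$ be the fibrewise compactification of $\cL$, and let $\pi\colon X\to\Sigma$ be the projection. We identify $B$ with the zero section, and $\cL\setminus B$ with $\R\times\cY$ through the function $s=\frac1{2\pi}\log|v|$. Put $s=-\infty$ on $B$ and $s=+\infty$ on the section at infinity. The group $G$ acts freely on $\cL\setminus B$.

\medskip\noindent{\sc Step 2: almost complex structures.} The connection $\theta_0$ lifts the structures $J_B$ and $J_B^i$ of Definition~\ref{def-count} to circle-invariant structures $J_0$ and $J_0^i$ on $X$. These are standard on the fibres of $X\to B$ and preserve the horizontal spaces. In particular $J_0\partial_s=R$, and $\pi$ is $J_0$-holomorphic.

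On $\R\times\cY$ we have the splitting $\langle\partial_s,R\rangle\oplus\xi\oplus H$, where $\xi$ is the contact structure of the fibres $Y$ and $H$ is the horizontal distribution of $\theta$. Let $J_1$ be equal to $J_0$ on the first two summands and to the lift of $j$ on $H$. Then $-ds\circ J_1=\theta$. The subbundles $\xi$ and $H$ are $d\theta$-orthogonal, and $d\theta$ tames $J_1$ on each of them. For $H$ this is the positivity of $\theta$. So the levels of $s$ are strictly pseudoconvex for $J_1$.

The difference $J_1-J_0$ vanishes on $\ker d\pi$ and takes values in $\ker d\pi$. Hence
\[
J=J_0+\chi(s)(J_1-J_0)
\]
is an almost complex structure for any function $\chi$. Take $\chi$ equal to $1$ near $0$ and supported in $(-1,1)$. Then $J$ is defined on all of $X$ and is $G$-invariant. The map $\pi$ is $J$-holomorphic, $J=J_0$ on the fibres of $\pi$, and the level $\{s=0\}$ is strictly pseudoconvex.

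Let $\kappa=1+|v|^2/(1+|v|^2)$. The form $d(\kappa\theta_0)$ extends to a closed invariant form on $X$ which tames $J$ on the fibres of $\pi$. Adding a large multiple of an area form on $\Sigma$, we get a $G$-invariant symplectic form $\Omega$ which tames $J$.

Finally, $J_0^i\to J_0$. We can therefore choose $G$-invariant structures $J^i\to J$ which equal $J_0^i$ on $\{s\leq-2\}$ and equal $J$ on $\{s\geq-1\}$. For large $i$ they are tamed by $\Omega$.

\medskip\noindent{\sc Step 3: the moduli space.} Regard $\sigma$ as a class in $X$. Let $\cM^i$ be the set of $J^i$-holomorphic stable maps of genus $\gamma$ and class $\sigma$ with image in $\{s\leq0\}$. It is closed in the space of all stable maps of this genus and class. By pseudoconvexity no element of $\cM^i$ meets $\{s=0\}$, so $\cM^i$ is also open. It is $G$-invariant.

\medskip\noindent{\sc Step 4: invariant curves for $J$.} Let $u$ be a $J$-holomorphic stable map of class $\sigma$ whose image is $G$-invariant and lies in $\{s\leq0\}$. We claim that the image lies in $B$.

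For all but finitely many $z\in\Sigma$, the image meets $\pi^{-1}(z)$ in a $G$-invariant set of at most $d$ points. Since $d<p$ and $G$ acts freely off $B$, these points lie in $B$. So every component on which $\pi\circ u$ is non-constant maps into $B$.

Any other non-constant component lies in a fibre of $\pi$. There $J=J_0$, and every finite level of $s$ is strictly pseudoconvex. If such a component were not contained in $B$, then $s$ would attain a finite maximum on it, which is impossible. The constant components map into $B$ because the domain is connected. This proves the claim.

\medskip\noindent{\sc Step 5: fixed points in $\cM^i$.} We claim that for large $i$ every fixed point of $G$ in $\cM^i$ has image in $B$. By Gromov compactness and Step 4, for large $i$ every fixed point $u$ has image in $\{s<-2\}$. There the projection $\cL\to B$ is holomorphic for $J^i$ and $J_B^i$. The fibres of $\cL$ contain no non-constant compact curves, so the projection of $u$ is again a stable map of genus $\gamma$ and class $\sigma$. By Definition~\ref{def-count} it is an embedding of a smooth curve. Thus the image of $u$ is the graph of a section of $\cL$ over an embedded curve in $B$. A $G$-invariant graph is the zero section, and the claim follows.

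\medskip\noindent{\sc Step 6.} For large $i$, the fixed points of $G$ in $\cM^i$ are therefore exactly the curves of the rigid count. Along each such curve $u$, the normal part of the linearized operator is the Cauchy--Riemann operator of the holomorphic line bundle $u^*\cL$. This bundle has degree $\delta>2\gamma-2$. So the operator is surjective, and its kernel is $W^r$ with $r=\delta+1-\gamma$. Proposition~\ref{prop-fix} gives
\[
\delta\leq\gamma-1+(p-1)\,v_p(\Phi).
\]
Since $\gamma\geq1$, this implies the theorem.
\end{proof}

\subsection{Counting curves}\label{sub-count}

Let $M$ be semipositive. We recall two results of Ruan and Tian \cite{RT}.

First, consider the equation $\bar\partial_Ju=\eta$ for maps $u\colon\Sigma\to M$, where $J$ is tamed by $\omega$ and $\eta$ is an inhomogeneous term. Let $A\in H_2(M;\Z)$ satisfy $c_1(A)=n(g-1)$, so that the expected dimension is zero. For generic $(J,\eta)$ there are finitely many solutions in the class $A$, all of them are regular, and there are no configurations with sphere bubbles in this class. Denote their signed count by $\Phi_{A,g}\in\Z$.

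Second, let $\mathsf E\in QH(M)$ be the quantum Euler class. It is defined by requiring that, for every $a$, the number $\int_M\mathsf E*a$ be the supertrace of quantum multiplication by $a$. The composition law gives
\begin{equation}\label{eq-tqft}
Z_g:=\sum_A\Phi_{A,g}\,T^{\omega(A)}=\int_M\mathsf E^{*g}\in\Z[[T]].
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop-field}]
\noindent{\sc Step 1.} The graphs of solutions of $\bar\partial_Ju=\eta$ are the holomorphic sections for a fibred almost complex structure $J_B$ on $B$. A $J_B$-holomorphic stable map of genus $g$ in the class $A+[\Sigma]$ consists of one such section and trees of spheres in the fibres. For generic $(J,\eta)$ there are no trees. So if $\Phi_{A,g}\neq0$, then $(A+[\Sigma],g,\Phi_{A,g})$ is a rigid count of degree $1$, with the constant sequence $J_B^i=J_B$. It remains to find such classes with $\omega(A)+v_p(\Phi_{A,g})\leq C_1g$.

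\medskip\noindent{\sc Step 2.} We compute $Z_g$, following \cite{Abrams}. The primitive idempotents of the even part split $QH(M)$ into local algebras $Q_i$ with residue field $\K$. The pairing $\int_Ma*b$ is non-degenerate on each of them.

The supertrace vanishes on the radical, so $\mathsf E$ annihilates the radical. If $Q_i$ has non-zero radical, the component $\mathsf E_i$ of $\mathsf E$ is thus not invertible. It then lies in the radical, and $\mathsf E_i*\mathsf E_i=0$. If instead $Q_i=\K\,1_i$, then $\mathsf E_i=y_i1_i$ with $y_i\int_M1_i=1$.

The second case does occur. Indeed, by hypothesis some $Q_i$ has even part $\K$. A product of two odd elements has square zero, so in this $Q_i$ it vanishes. By non-degeneracy, $Q_i$ has no odd part.

Grouping equal values together, we obtain from \eqref{eq-tqft}
\[
Z_g=n_1y_1^{g-1}+\dots+n_ly_l^{g-1}\qquad(g\geq2),
\]
where $l\geq1$, the $y_i$ are distinct and non-zero, and the $n_i$ are positive integers. The $y_i$ are eigenvalues of multiplication by $\mathsf E$, so they are algebraic over the fraction field of $\Z[[T]]$.

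\medskip\noindent{\sc Step 3.} The formula
\[
w\Big(\sum_k a_kT^k\Big)=\min_k\big(v_p(a_k)+k\big)
\]
defines a valuation on $\Z[[T]]$, namely the Gauss valuation of the $p$-adic disc of radius $1/p$. Extend it to a field containing the $y_i$. Inverting a Vandermonde matrix, we find elements $c_0,\dots,c_{l-1}$ of this field such that
\[
n_1y_1^{g-1}=c_0Z_g+\dots+c_{l-1}Z_{g+l-1}\qquad\text{for all }g\geq2.
\]
Therefore
\[
\min_{0\leq i<l}w(Z_{g+i})\leq(g-1)\,w(y_1)+\mathrm{const}.
\]
So there is a constant $C_1$ such that $w(Z_g)\leq C_1g$ for infinitely many $g$.

For such $g$, some coefficient $a_k$ of $Z_g$ satisfies $v_p(a_k)+k\leq C_1g$. This coefficient is the finite sum of the numbers $\Phi_{A,g}$ with $\omega(A)=k$. At least one of them is non-zero and has $v_p(\Phi_{A,g})\leq v_p(a_k)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-surface}]
Let $J_B$ be a product complex structure on $B$. Let $J_B^i\to J_B$ be generic structures compatible with a product K\"ahler form. The class $\sigma$ is Poincar\'e dual to the canonical class. Hence $\sigma^2+c_1(\sigma)=0$ and $\gamma=\sigma^2+1$.

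Every map from a sphere or a torus to $B$ has zero area. So a simple $J_B^i$-holomorphic curve with smooth connected domain has genus $\gamma'\geq2$. Let $A$ be its class. By genericity the curve is regular, and $\iota:=c_1(A)+\gamma'-1$, which is half its index, is non-negative. The adjunction formula reads $A^2-c_1(A)=2\gamma'-2+2\delta'$, where $\delta'\geq0$ vanishes exactly for embedded curves. Thus
\begin{equation}\label{eq-adj}
A^2+c_1(A)=2\iota+2\delta'\geq0,\qquad A^2=\iota+(\gamma'-1)+2\delta'>0 .
\end{equation}

Consider a stable map of genus $\gamma$ in the class $\sigma$. Let its distinct underlying simple curves have classes $A_k$ and total multiplicities $m_k$. Then
\[
0=\sum_km_k\big(A_k^2+c_1(A_k)\big)+\sum_k(m_k^2-m_k)A_k^2+2\sum_{k<l}m_km_l\,A_k\cdot A_l .
\]
Every term is non-negative, by \eqref{eq-adj} and positivity of intersections, so every term vanishes. Since the image is connected, there is a single simple curve. It has multiplicity one and index zero, and it is embedded of genus $\gamma$. Any further components would form constant rational trees, which stability excludes. This verifies the first condition of Definition~\ref{def-count}.

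We have $b^+(B)>1$, so by Taubes' theorem \cite{Taubes} the Gromov invariant of the canonical class is $\pm1$. As there are no holomorphic spheres or tori, this invariant is the signed count of embedded, possibly disconnected, $J_B^i$-holomorphic curves in the class $\sigma$. We check that for large $i$ all these curves are connected.

Otherwise, for infinitely many $i$, there are two disjoint components. Their classes are orthogonal and have positive squares. Their areas are bounded, and by \eqref{eq-adj} their genera are at most $\sigma^2+1$. By Gromov compactness we may pass to a subsequence along which both classes are constant and are represented by $J_B$-holomorphic curves. We obtain two orthogonal classes of type $(1,1)$ with positive squares, contradicting the Hodge index theorem. So $\Phi=\pm1$ for all large $i$.
\end{proof}

\begin{rem}
Semipositivity is used only in Proposition~\ref{prop-field}, to make the fixed curves regular and free of automorphisms. We have not removed this assumption. We also do not know whether the quasi-morphisms obtained here vanish on all isotopies with displaceable support, which is why Corollary~\ref{cor-ham}(2) is stated for small discs.
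\end{rem}

For tori neither source of rigid counts is available. The norm $\nu$ is nevertheless stably unbounded for those prequantizations of tori which are treated in \cite{FPR}.

\begin{question}
Does a prequantization of $T^2$ have a Maslov quasi-morphism? Equivalently, does it satisfy the Milnor--Wood inequality?
\end{question}

\begin{thebibliography}{GKPS21}

\bibitem[AMS23]{AMS} M. Abouzaid, M. McLean, I. Smith, {\it Gromov--Witten invariants in complex and Morava-local $K$-theories}. {\tt arXiv:2307.01883}.

\bibitem[Ab00]{Abrams} L. Abrams, {\it The quantum Euler class and the quantum cohomology of the Grassmannians}. Israel J. Math. {\bf 117} (2000), 335--352.

\bibitem[AFM15]{AFM} P. Albers, U. Fuchs, W. Merry, {\it Orderability and the Weinstein conjecture}. Compos. Math. {\bf 151} (2015), 2251--2272.

\bibitem[AK23]{AK} P. Albers, J. Kang, {\it Rabinowitz Floer homology of negative line bundles and Floer Gysin sequence}. {\tt arXiv:2207.07179}.

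\bibitem[At74]{Atiyah} M. Atiyah, {\it Elliptic operators and compact groups}. Lecture Notes in Math. 401, Springer, 1974.

\bibitem[AB68]{AB} M. Atiyah, R. Bott, {\it A Lefschetz fixed point formula for elliptic complexes II}. Ann. of Math. {\bf 88} (1968), 451--491.

\bibitem[AS68]{AS} M. Atiyah, G. Segal, {\it The index of elliptic operators II}. Ann. of Math. {\bf 87} (1968), 531--545.

\bibitem[BKK24]{BKK} J. Bae, J. Kang, S. Kim, {\it Rabinowitz Floer homology for prequantization bundles and Floer Gysin sequence}. {\tt arXiv:2311.17866}.

\bibitem[BS07]{BenSimon} G. Ben Simon, {\it The nonlinear Maslov index and the Calabi homomorphism}. Commun. Contemp. Math. {\bf 9} (2007), 769--780.

\bibitem[BZ15]{BZ} M. S. Borman, F. Zapolsky, {\it Quasimorphisms on contactomorphism groups and contact rigidity}. Geom. Topol. {\bf 19} (2015), 365--411.

\bibitem[C09]{Cal} D. Calegari, {\it scl}. MSJ Memoirs 20, Math. Soc. Japan, 2009.

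\bibitem[CKZ26]{CKZ} D. Cant, E. Kilgore, J. Zhang, {\it Equivariant Floer cohomology for contactomorphisms of quotient spaces}. {\tt arXiv:2602.21152}.

\bibitem[EKP06]{EKP} Y. Eliashberg, S. S. Kim, L. Polterovich, {\it Geometry of contact transformations and domains: orderability versus squeezing}. Geom. Topol. {\bf 10} (2006), 1635--1747.

\bibitem[ElP00]{EP} Y. Eliashberg, L. Polterovich, {\it Partially ordered groups and geometry of contact transformations}. Geom. Funct. Anal. {\bf 10} (2000), 1448--1476.

\bibitem[En04]{Entov} M. Entov, {\it Commutator length of symplectomorphisms}. Comment. Math. Helv. {\bf 79} (2004), 58--104.

\bibitem[EnP03]{EP03} M. Entov, L. Polterovich, {\it Calabi quasimorphism and quantum homology}. Int. Math. Res. Not. (2003), 1635--1676.

\bibitem[EnP08]{EP08} M. Entov, L. Polterovich, {\it Symplectic quasi-states and semi-simplicity of quantum homology}. In {\it Toric topology}, Contemp. Math. {\bf 460} (2008), 47--70.

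\bibitem[EH01]{EH} J. Etnyre, K. Honda, {\it Knots and contact geometry I: torus knots and the figure eight knot}. J. Symplectic Geom. {\bf 1} (2001), 63--120.

\bibitem[FPR12]{FPR} M. Fraser, L. Polterovich, D. Rosen, {\it On Sandon-type metrics for contactomorphism groups}. {\tt arXiv:1207.3151}.

\bibitem[Gir01]{Giroux} E. Giroux, {\it Structures de contact sur les vari\'et\'es fibr\'ees en cercles au-dessus d'une surface}. Comment. Math. Helv. {\bf 76} (2001), 218--262.

\bibitem[Giv90]{Givental} A. Givental, {\it Nonlinear generalization of the Maslov index}. Adv. Soviet Math. {\bf 1} (1990), 71--103.

\bibitem[GKPS21]{GKPS} G. Granja, Y. Karshon, M. Pabiniak, S. Sandon, {\it Givental's non-linear Maslov index on lens spaces}. Int. Math. Res. Not. (2021).

\bibitem[H23]{Hirschi} A. Hirschi, {\it Properties of Gromov--Witten invariants defined via global Kuranishi charts}. {\tt arXiv:2312.10625}.

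\bibitem[HS24]{HS} A. Hirschi, M. Swaminathan, {\it Global Kuranishi charts and a product formula in symplectic Gromov--Witten theory}. {\tt arXiv:2212.11797}.

\bibitem[K19]{Kh} M. Khanevsky, {\it Quasimorphisms on surfaces and continuity in the Hofer norm}. Preprint (2019).

\bibitem[L04]{Lerman} E. Lerman, {\it Contact fiber bundles}. J. Geom. Phys. {\bf 49} (2004), 52--66.

\bibitem[Po01]{Pbook} L. Polterovich, {\it The geometry of the group of symplectic diffeomorphisms}. Lectures in Mathematics ETH Z\"urich, Birkh\"auser, 2001.

\bibitem[Py06]{Py} P. Py, {\it Quasi-morphismes et invariant de Calabi}. Ann. Sci. \'Ecole Norm. Sup. {\bf 39} (2006), 177--195.

\bibitem[RT95]{RT} Y. Ruan, G. Tian, {\it A mathematical theory of quantum cohomology}. J. Differential Geom. {\bf 42} (1995), 259--367.

\bibitem[Ry10]{Ryb} T. Rybicki, {\it Commutators of contactomorphisms}. Adv. Math. {\bf 225} (2010), 3291--3326.

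\bibitem[S10]{Sandon} S. Sandon, {\it An integer-valued bi-invariant metric on the group of contactomorphisms of $\R^{2n}\times S^1$}. J. Topol. Anal. {\bf 2} (2010), 327--339.

\bibitem[T00]{Taubes} C. H. Taubes, {\it Seiberg--Witten and Gromov invariants for symplectic $4$-manifolds}. International Press, 2000.

\bibitem[Y26]{Yan} G. Yan, {\it Equivariant localization for $K(n)$-local Gromov--Witten invariants with applications to Gopakumar--Vafa invariants}. {\tt arXiv:2611.30975}.

\bibitem[Z20]{Zap} F. Zapolsky, {\it Quasi-morphisms on contactomorphism groups and Grassmannians of $2$-planes}. Geom. Dedicata {\bf 207} (2020), 287--309.

\end{thebibliography}

\end{document}
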